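\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{prob*}{Problem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\up}{{\uparrow}}

\title{Displacement, conjugacy and axes in weakly modular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

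\begin{document}

\begin{abstract}
Weakly modular graphs are a common generalization of median, Helly and systolic graphs, but they are not known to carry the combings on which the group theory of these subclasses rests.
We prove that every group acting geometrically on a weakly modular graph has solvable conjugacy problem, and that each of its elements of infinite order has a power that translates a geodesic line.
In particular, translation lengths are rational and discrete, finitely generated abelian subgroups are undistorted, and polycyclic subgroups are virtually abelian.
These results rest on a fixed point theorem.
For a nonexpansive self-map of a weakly modular graph of bounded degree, the minimal displacement equals the translation length, and the sublevel sets of the displacement function are connected, both up to an additive constant that depends only on the degree.
The proofs replace convexity by a Lefschetz argument, whose homological input is the partition recently used to show that weakly modular graphs have diagonal magnitude homology.
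\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
Weakly modular graphs are defined by two conditions on distances, the triangle condition and the quadrangle condition.
Median graphs, Helly graphs and the $1$-skeletons of systolic complexes satisfy them \cite{CCHO20}, and so do the $1$-skeletons of Euclidean buildings of type $\widetilde A_n$ and suitable Cayley graphs of Garside groups \cite{HH22}.
Chalopin, Chepoi, Hirai, and Osajda \cite{CCHO20} proposed weak modularity as a general form of combinatorial nonpositive curvature.
They proved a local-to-global theorem and a quadratic isoperimetric inequality, which solves the word problem for groups acting geometrically on these graphs.
Recently, Misawa, Nishimura, Saito, and Tanaka \cite{MNST26} added a homological property: finite weakly modular graphs have diagonal magnitude homology.

Beyond the word problem, a group acting geometrically on a $\mathrm{CAT}(0)$ space has two basic properties.
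Its conjugacy problem is solvable, and each element of infinite order has an axis \cite{BH99}.
This suggests the following test of weak modularity as a curvature condition.

\begin{prob*}
Do these properties hold for every group acting geometrically on a weakly modular graph?
\end{prob*}

The main subclasses have been treated one at a time.
Cubical groups \cite{NR98}, systolic groups \cite{JS06} and Helly groups \cite{CCGHO25} are biautomatic, so the work of Gersten and Short \cite{GS91} solves their conjugacy problem.
The automorphisms of the corresponding spaces were classified by Haglund \cite{Hag23}, Elsner \cite{Els09}, and Haettel and Osajda \cite{HO21}.
These arguments use hyperplanes, convexity of balls, or the Helly property.
A general weakly modular graph has none of these features, and to our knowledge both parts of the problem have remained open.

In this paper, we give a positive answer to both parts. As for cube complexes, one has to pass to a power of an element to obtain an axis in the graph.

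\smallskip
\paragraph{\textit{The displacement function}}
Let $G=(V,E)$ be a connected graph, finite or infinite.
A map $g\colon V\to V$ is \emph{nonexpansive} if $d(gx,gy)\le d(x,y)$ for all $x,y\in V$.
Its \emph{translation length} and the sublevel sets of its displacement function are
\[
\tau(g)=\lim_{k\to\infty}\frac{d(x,g^kx)}{k},\qquad
\Min_\lambda(g)=\{x\in V\mid d(x,gx)\le\lambda\}.
\]
By subadditivity, the limit exists, is independent of $x$, and satisfies $k\tau(g)\le d(x,g^kx)$ for all $x$ and $k\ge0$.

\begin{mainthm}[Theorem~\ref{thm:displacement}]\label{thmA}
For every $\Delta$ there is a constant $C$ such that the following hold for every nonexpansive self-map $g$ of a weakly modular graph with degrees at most $\Delta$.
\begin{enumerate}[(i)]
\item Some vertex $x$ satisfies $d(x,gx)\le\tau(g)+C$.
\item For every $\lambda$, any two vertices of $\Min_\lambda(g)$ are joined by a path in $\Min_{\lambda+C}(g)$.
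\end{enumerate}
\end{mainthm}

For finite graphs, (i) is a Brouwer-type theorem: every nonexpansive self-map moves some vertex by at most $C$, however large the graph is.
It is a counterpart of the fixed cube and fixed clique theorems for median and Helly graphs \cite{BvdV87,Qui85}.
By \cite[Theorem~C]{MNST26}, it applies to every finite diagonal graph that is locally weakly modular.
The antipodal map of a hypercube shows that $C$ must depend on $\Delta$.
Under convexity hypotheses, statements related to (i) and (ii) are due to Gaubert and Vigeral \cite{GV12} and to Bruck \cite{Bru73}, respectively.

\smallskip
\paragraph{\textit{The conjugacy problem}}
An action of a group on a locally finite graph by automorphisms is \emph{geometric} if it has finite vertex stabilizers and finitely many vertex orbits.
Theorem~\ref{thmA}~(ii) allows us to pass between two conjugate elements by short conjugations, without ever meeting a much longer element.

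\begin{mainthm}[Theorem~\ref{thm:conjugacy}]\label{thmB}
Let $\Lambda$ act geometrically on a weakly modular graph.
Then $\Lambda$ has solvable conjugacy problem, and the centralizer of each element is finitely generated.
For every $T$, only finitely many conjugacy classes have translation length at most $T$.
In particular, there are finitely many conjugacy classes of torsion elements.
\end{mainthm}

\paragraph{\textit{Axes}}
Theorem~\ref{thmA} does not exclude elements of infinite order with translation length zero.
To exclude them, we prove a fixed point theorem for two commuting elements (see Theorem~\ref{thm:commuting}).
It leads to a statement with no additive error.

\begin{mainthm}[Theorem~\ref{thm:axis} and Corollary~\ref{cor:subgroups}]\label{thmC}
Let $\Lambda$ act geometrically on a weakly modular graph $G$.
Every element of infinite order has a power that acts as a nontrivial translation on a bi-infinite geodesic of $G$.
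Consequently, translation lengths are rational, finitely generated abelian subgroups are undistorted, and polycyclic subgroups are virtually abelian.
\end{mainthm}

We do not construct a combing, and we do not know whether these groups are biautomatic.

\smallskip
\paragraph{\textit{From the reducible condition to fixed points}}
The diagonality theorem of \cite{MNST26} comes from a partition of the vertex set, called the reducible condition.
We run the recursion of that paper in the poset of balls, and deduce that finite unions of large balls are highly acyclic at a fixed scale.
Such unions can be chosen almost invariant under a given nonexpansive map.
Acyclicity in a range of degrees does not force a fixed point, as the antipodal map of a sphere shows, so we also need a bound on dimension.
Finiteness of the asymptotic dimension is known for finite-dimensional $\mathrm{CAT}(0)$ cube complexes \cite{Wri12} and for certain systolic complexes \cite{BCGO26}.
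We prove the bound that we need by adapting a coloring method of Bonamy et al.\ \cite{BBE24}.
Finally, a chain-level form of Dold's fixed point transfer \cite{Dol76} turns families of almost invariant sets into chains of almost fixed vertices.

\smallskip
\paragraph{\textit{Organization of the paper}}
Section~\ref{sec:pre} collects the metric and homological tools.
Section~\ref{sec:balls} studies the poset of balls, and Section~\ref{sec:covers} constructs covers of bounded multiplicity.
We prove Theorem~\ref{thmA} in Section~\ref{sec:displacement}, and Theorems~\ref{thmB} and~\ref{thmC} in Section~\ref{sec:groups}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
Let $G=(V,E)$ be a connected simple graph with distance $d$.
We write $\Gamma(u)$ for the set of neighbors of $u$, $\Gamma(S)$ for $\bigcup_{s\in S}\Gamma(s)$, $B(u,r)$ for the closed ball, and $d_u$ for the function $d(u,\cdot)$.
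Put
\[
I(u,x)=\{v\in V\mid d(u,v)+d(v,x)=d(u,x)\},\qquad S_u(x)=\Gamma(u)\cap I(u,x).
\]
Note that $S_u(x)\subseteq S_u(y)$ if $x\in I(u,y)$.
Following \cite{MNST26}, the \emph{target set} of $S\subseteq\Gamma(u)$ is $T_u(S)=\{x\in V\mid S\cap S_u(x)\ne\emptyset\}$.

\subsection{Weakly modular graphs}
The graph $G$ is \emph{weakly modular} if two vertices $v,w$ with $d(x,v)=d(x,w)=r$ have a common neighbor at distance $r-1$ from $x$ in each of the following cases:
\begin{itemize}
\item[(TC)] $v$ and $w$ are adjacent;
\item[(QC)] $d(v,w)=2$, and $v,w$ have a common neighbor at distance $r+1$ from $x$.
\end{itemize}
From now on, $G$ is weakly modular and has degrees at most $\Delta$, where $\Delta\ge1$.

The facts in the next lemma are essentially known.
Part (ii) is the reducible condition of \cite[Sections~3.1 and~5.1]{MNST26}, and part (iv) is the stability of intervals in the sense of Lang \cite{Lan13}, see \cite{CCGHO25}.

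\begin{lemma}\label{lem:metric}
The following statements hold.
\begin{enumerate}[(i)]
\item If $w\in S_u(x)$, then $S_u(x)=\{w\}\cup(\Gamma(u)\cap\Gamma(S_w(x)))$.
Hence, if $v\in I(u,x)\cap I(u,y)$ and $S_v(x)=S_v(y)$, then $S_u(x)=S_u(y)$.
\item Let $S\subseteq\Gamma(u)$, $w\in\Gamma(u)\setminus S$ and $R=\Gamma(w)\cap(\{u\}\cup\Gamma(u)\cup\Gamma(S))$.
Then $V=\bigl(T_u(\{w\})\setminus T_u(S)\bigr)\sqcup T_w(R)$.
\item For all $x,y,z$, some vertex of $I(x,y)\cap I(x,z)$ is within $d(y,z)$ of both $y$ and $z$.
\item If $v\in I(x,y)$, then $I(x',y')$ meets $B(v,d(x,x')+d(y,y'))$ for all $x',y'$.
\item If $u\notin I(a,y)$, then some $w\in S_u(y)$ satisfies $d(a,w)\le d(a,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (TC) or (QC), each $s\in S_u(x)\setminus\{w\}$ has a neighbor in $S_w(x)$.
The other inclusion is the triangle inequality.
For the last assertion, apply the formula along a geodesic from $v$ to $u$.

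(ii) If $d(u,x)<d(w,x)$, then $u\in R\cap S_w(x)$.
If $d(u,x)=d(w,x)$, then (TC) gives a vertex of $R\cap S_w(x)$.
If $w\in S_u(x)$, then $S_w(x)$ avoids $\{u\}\cup\Gamma(u)$, and by (i) it meets $\Gamma(S)$ exactly when $x\in T_u(S)$.

(iii) By \cite{Che89} (see also \cite[Section~2.1]{CCGHO25}), there are vertices $x',y',z'$ at equal mutual distances such that $d(x,y)=d(x,x')+d(x',y')+d(y',y)$, and likewise for the other two pairs.
Then $x'$ lies in both intervals, and $d(x',y)=d(z',y')+d(y',y)\le d(y,z)$.
The same bound holds for $d(x',z)$.

(iv) It suffices to treat the case where $x=x'$ and $y,y'$ are adjacent.
We use induction on $d(v,y)$.
The claim is clear if $v=y$ or $y\in I(x,y')$.
Otherwise, using (TC) if $d(x,y)=d(x,y')$, we find $y_1\in S_y(x)\cap I(x,y')$.
Choose $w\in S_y(v)$, so that $v\in I(x,w)$.
If $w=y_1$, we are done.
If not, (i) gives a neighbor $y_2\in S_w(x)$ of $y_1$.
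By induction, $I(x,y_2)\subseteq I(x,y')$ meets $B(v,1)$.

(v) Suppose that $d(a,w)=d(a,u)+1$ for all $w\in S_u(y)$.
We show $u\in I(a,y)$ by induction on $d(a,u)$.
Let $u\ne a$ and $s\in S_u(a)$.
Then $s$ is neither in $S_u(y)$ nor adjacent to a vertex of $S_u(y)$, so (TC) forces $u\in S_s(y)$.
By (i), every vertex of $S_s(y)$ is at distance $d(a,s)+1$ from $a$.
Thus $s\in I(a,y)$ by induction, and hence $u\in I(a,y)$.
\end{proof}

\subsection{Homology}
Chains and homology have coefficients in $\mathbb F_2$, and all chain maps preserve the augmentation.
A complex is \emph{$k$-acyclic} if its reduced homology vanishes in degrees at most $k$.
In particular, $(-1)$-acyclic means nonempty.
We identify a poset with its order complex.
We use three standard facts (see \cite{Mun84}).
\begin{itemize}
\item[(H1)] The union of two $k$-acyclic subcomplexes with $(k-1)$-acyclic intersection is $k$-acyclic.
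A $k$-acyclic complex remains $k$-acyclic if we delete a vertex whose link is $k$-acyclic.
\item[(H2)] Let $L$ be a finite regular CW complex of dimension at most $m$.
Let $(X_\alpha)$ be $(m-1)$-acyclic subcomplexes of a complex $X$, indexed by the cells of $L$ and increasing for the face order.
Then some chain map $C_*(L)\to C_*(X)$ sends each $\alpha$ into $C_*(X_\alpha)$.
\item[(H3)] Let $K$ be a finite simplicial complex of dimension at most $n$.
If a chain map $\psi\colon C_*(K)\to C_*(K)$ factors through the chains of an $n$-acyclic complex, then the number of simplices $\sigma$ that occur in $\psi(\sigma)$ is odd.
\end{itemize}
They follow from the Mayer--Vietoris sequence, the acyclic carrier theorem and the Hopf trace formula, respectively.

\section{The poset of balls}\label{sec:balls}

Let $\cP=V\times\Z$, ordered by
\[
(x,i)\le(y,j)\iff d(x,y)\le j-i.
\]
This poset is graded by the height $\hgt(x,i)=i$.
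We write $(x,i)+e=(x,i+e)$, and $\up A$ for the up-set generated by $A\subseteq\cP$.

\subsection{Upper bounds}

\begin{lemma}\label{lem:join}
Let $p_1,\dots,p_k\in B(a,s)\times(-\infty,s]$ have an upper bound $q$.
Then they have an upper bound $p\le q$ in $B(a,3^{k-1}s)\times(-\infty,3^{k-1}s]$.
In particular, the intersection of two finitely generated up-sets is finitely generated.
\end{lemma}

\begin{proof}
By induction we may assume $k=2$.
Write $p_1=(y,i)$, $p_2=(z,i')$ and $q=(x,j)$.
Let $v$ be the vertex given by Lemma~\ref{lem:metric}~(iii), and put $p=(v,\max\{i+d(y,v),\,i'+d(z,v)\})$.
Then $p$ is an upper bound in $B(a,3s)\times(-\infty,3s]$.
Moreover, $\hgt(p)+d(v,x)=\max\{i+d(y,x),\,i'+d(z,x)\}\le j$, so $p\le q$.
\end{proof}

In the next estimate, the constant does not depend on the number of up-sets involved.

\begin{lemma}\label{lem:error}
Put $C_1=3^{\Delta+1}$.
Let $\cI$ be an intersection of principal up-sets, and let $z\le q$ and $e\in\Z_{\ge0}$ satisfy $q\in\cI$ and $z+e\in\cI$.
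Then there is $z'\in\cI$ with $z\le z'\le q$ and $\hgt(z')\le\hgt(z)+C_1e$.
\end{lemma}

\begin{proof}
We may assume $e\ge1$ and $z=(u,0)$. Write $q=(y,k)$.
Let $p=(a,i)$ generate one of the given up-sets.
We claim that there is $z_p$ of height at most $1$ with $z\le z_p\le q$ and $p\le z_p+(e-1)$.

If $p\le z+(e-1)$, take $z_p=z$.
If $z+1\le q$, take $z_p=z+1$.
In the remaining case, $d(a,u)=e-i$ and $d(u,y)=k$, so $d(a,y)\le k-i<d(a,u)+d(u,y)$.
Take $z_p=(w,1)$, where $w$ is given by Lemma~\ref{lem:metric}~(v).

At most $\Delta+2$ elements of height at most $1$ lie in $\up z$.
By Lemma~\ref{lem:join}, the elements $z$ and $z_p$ have a common upper bound $z_1\le q$ of height at most $C_1$.
Then $z_1+(e-1)\in\cI$, and we conclude by induction on $e$.
\end{proof}

\subsection{Acyclic bands}
The following lemma is the counterpart in $\cP$ of the recursive reduction in \cite[Section~3]{MNST26}.

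\begin{lemma}\label{lem:CM}
For $p<q$ and $r\ge1$, the poset $\{z\mid p<z\le q,\ \hgt(z)\le\hgt(p)+r\}$ is $(r-2)$-acyclic.
\end{lemma}

\begin{proof}
For $p=(u,i)$ and $S\subseteq\Gamma(u)$, let $\cI(p,S)=\up\bigl((\{u\}\cup S)\times\{i+1\}\bigr)$.
An element $(x,j)$ belongs to $\cI(p,S)$ exactly when $j-i>d(u,x)$, or $j-i=d(u,x)$ and $x\in T_u(S)$.
Let $w$ and $R$ be as in Lemma~\ref{lem:metric}~(ii), and put $p'=(w,i+1)$. Then
\begin{equation}\label{eq:colon}
\cI(p,S)\cap\up p'=\cI(p',R).
\end{equation}
Indeed, if $j-i\ge d(w,x)+2$, then $(x,j)$ lies in both sides.
If $j-i=d(w,x)+1$, then it lies in the left side exactly when $x\notin T_u(\{w\})\setminus T_u(S)$, and in the right side exactly when $x\in T_w(R)$.

Put $P(p,S,r)=\{z\in\cI(p,S)\mid z\le q,\ \hgt(z)\le\hgt(p)+r\}$.
We show by induction on $(r,|S|)$ that this poset is $(r-2)$-acyclic whenever $q\in\cI(p,S)$.
The lemma is the case $S=\Gamma(u)$.
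For $r=1$ the poset is nonempty, and for $S=\emptyset$ it is a cone.
Let $r\ge2$.
The poset $P(p,S\cup\{w\},r)$ is the union of two up-closed subsets, namely $P(p,S,r)$ and the set of its elements in $\up p'$.
The latter is a cone or is empty.
If both subsets are nonempty, then $q\in\cI(p',R)$ and their intersection is $P(p',R,r-1)$, by \eqref{eq:colon}.
In each case the claim follows from the induction hypothesis and (H1).
\end{proof}

\begin{lemma}\label{lem:regularity}
Let $k\ge-1$, and let $\cI$ be generated by a finite subset of $B(a,s)\times(-\infty,s]$.
Then $\cI_{<q}$ is $k$-acyclic for every $q\in\cI$ with $\hgt(q)>3^{k+1}s$.
\end{lemma}

\begin{proof}
We use induction on $k$, and then on the number of generators.
Since $q$ is not a generator, $\cI_{<q}$ is nonempty, and it is a cone if there is one generator.
Let $k\ge0$ and $\cI=\cI'\cup\up p$, where $\cI'$ has fewer generators.
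We may assume $q\in\cI'\cap\up p$, since otherwise one of the two parts has no element below $q$.
By Lemma~\ref{lem:join}, the up-set $\cI'\cap\up p$ is generated by a finite subset of $B(a,3s)\times(-\infty,3s]$.
Hence $(\cI'\cap\up p)_{<q}$ is $(k-1)$-acyclic, and (H1) applies.
\end{proof}

For the rest of the paper, put
\[
n=\Delta,\qquad m=2n+1.
\]

\begin{defi}
A \emph{potential} is a function $f=\min_{a\in X}(d_a+c_a)$, where $X\subseteq V$ is finite and nonempty and $c_a\in\Z$.
The vertices of $X$ are its \emph{centers}.
Put $\cI(f)=\{(x,i)\mid f(x)\le i\}$.
We call $f$ \emph{regular} if $\cI(f)_{<q}$ is $(m-1)$-acyclic for every $q\in\cI(f)$ of positive height.
The \emph{bands} of $f$ are the finite posets
\[
\cB(f)=\{z\in\cI(f)\mid -m\le\hgt(z)\le0\},\qquad \cB(f,q)=\{z\in\cB(f)\mid z\le q\}.
\]
\end{defi}

Potentials are $1$-Lipschitz, and they correspond to the nonempty finitely generated up-sets.
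By Lemma~\ref{lem:join}, the maximum of finitely many potentials is a potential.

\begin{prop}\label{prop:band}
Let $f$ be a potential whose set of centers has diameter at most $s$.
\begin{enumerate}[(i)]
\item If $\min f\le-3^ms$, then $f$ is regular.
\item If $f$ is regular, then $\cB(f)$ is $(m-1)$-acyclic, and so is $\cB(f,q)$ for every $q\in\cI(f)$ with $\hgt(q)\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The up-set $\cI(f)$ is generated by the elements $(a,f(a))$, where $a$ is a center, and $f(a)\le\min f+s$.
Apply Lemma~\ref{lem:regularity} with $k=m-1$ to $\cI(f-\min f)$.

(ii) Start with the finite poset $\cI(f)_{\le q}$, which is a cone.
Delete its elements of positive height in order of decreasing height.
When $z$ is deleted, its link is $\cI(f)_{<z}$, which is $(m-1)$-acyclic.
Next delete the elements of height less than $-m$ in order of increasing height.
Now the link of $z$ is $\{z'\mid z<z'\le q,\ \hgt(z')\le0\}$, which is $(m-1)$-acyclic by Lemma~\ref{lem:CM}.
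By (H1), the remaining poset $\cB(f,q)$ is $(m-1)$-acyclic.
It equals $\cB(f)$ for a suitable $q$.
\end{proof}

\section{Covers of bounded multiplicity}\label{sec:covers}

\subsection{The dimension bound}
This section supplies the finite-dimensional complex to which we apply (H3).

\begin{prop}\label{prop:cover}
There is a positive integer $D$, depending only on $\Delta$, and a cover of $V$ by sets of diameter at most $D$ with the following properties.
Each vertex lies in at most $n+1$ members, and each ball $B(x,m)$ is contained in a member.
\end{prop}

A coloring of a subset of a metric space is \emph{$(t,D)$-bounded} if two points joined by a monochromatic sequence with steps at most $t$ are at distance at most $D$.
A family of subsets of metric spaces has \emph{dimension at most $k$} if for every $t$ there is $D$ such that each member has a $(t,D)$-bounded coloring with $k+1$ colors.
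This is the uniform version of asymptotic dimension.

Diameters are always measured in the ambient metric.
Let $M$ be a connected graph whose vertices are points of a metric space and whose edges have length at most $t$.
If $\emptyset\ne M'\subseteq V(M)$ and the components of $M-M'$ have diameter at most $D$, then
\begin{equation}\label{eq:absorb}
\diam M\le\diam M'+2D+2t,
\end{equation}
and the ends of a path whose interior avoids $M'$ are at distance at most $D+2t$.
Coloring one set at scale $t$ and a second at scale $D+2t$ therefore gives the finite union theorem of \cite{BD01}.
We use it in the following form.
If a family has dimension at most $k$, then for fixed $b$ and $r$ so does the family of $r$-neighborhoods of unions of at most $b$ members in a common space.

\subsection{Gluing along a chordal graph}
A graph is \emph{chordal} if it has no induced cycle of length at least $4$.
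The next lemma adapts the buffer zones used for graphs of bounded treewidth in \cite{BBE24}.

\begin{lemma}\label{lem:gluing}
Let $\cW$ be a family of dimension at most $k$.
For all $b,t\ge1$ there is $D$ with the following property.
Let $H$ be a finite graph on points of one of the ambient spaces, with edges of length at most $t$.
Let $Q$ be a finite chordal graph whose cliques have at most $b$ vertices.
Suppose that $\chi\colon V(H)\to V(Q)$ sends adjacent vertices to equal or adjacent vertices, and that each fiber of $\chi$ lies in a member of $\cW$.
Then $H$ has a coloring with $k+2$ colors whose monochromatic components have diameter at most $D$.
\end{lemma}

\begin{proof}
We use induction on $b$.
For $b=1$, each component of $H$ lies in one fiber.
Let $b\ge2$.
We may assume that $Q$ is connected, and we divide it into layers by the distance from a root.
We recall two standard facts (compare \cite{KP08}).

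First, if $Q'$ is a component of the union of the layers $\ge i$, then its neighbors in layer $i-1$ form a clique.
Indeed, two nonadjacent ones would be joined by a shortest path through $Q'$ and by a shortest path through the layers $<i-1$, giving an induced cycle of length at least $4$.
Second, a clique in layer $i\ge1$ has a common neighbor in layer $i-1$.
To see this, let $v$ in layer $i-1$ have the most neighbors in the clique, and suppose that it misses a vertex $w$ of the clique.
A neighbor $v'$ of $w$ in layer $i-1$ misses some neighbor $w'$ of $v$ in the clique, and then $v,w',w,v'$ is an induced $4$-cycle by the first fact.
Thus cliques within a layer have at most $b-1$ vertices.

\smallskip
\noindent\textbf{Step 1: Zones.}
Put $c=k+2$ and $p=2c+1$, and let $\nu(x)$ be the layer of $\chi(x)$.
Below, $i$ denotes a multiple of $p$.
For $i\le\nu(x)<i+p$, define
\[
\eta(x)=i+\min\bigl\{p,\ d_H(x,\{\nu<i\})\bigr\},
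\]
where the distance may be infinite.
We have $\nu(x)\ge i$ exactly when $\eta(x)>i$.
Moreover, $\eta$ changes by at most $1$ along an edge, because $\eta=i+p$ on layer $i+p-1$.

Call $x$ a \emph{core vertex} if $p$ divides $\eta(x)$.
For $1\le j\le2c$, a \emph{zone of type $j$} consists of the vertices with $\eta=i+j$ that are mapped into one component of the layers $\ge i$.
By the first fact, a zone lies within distance $2ct$ of at most $b$ fibers.
Hence the family of all zones has dimension at most $k$.

\smallskip
\noindent\textbf{Step 2: The coloring.}
We assign a stage to each vertex.
A zone of type $j\le c$ has stage $j$.
The core vertices in layer $i+p-l$, where $1\le l\le p$, have stage $c+l$.
A zone of type $j>c$ has stage $p+j$.

Put $D_0=0$.
At stage $s$, let $t_s=D_{s-1}+2t$ and use the colors $1,\dots,c$ as follows.
Give each zone of type $j$ a $(t_s,D_s')$-bounded coloring that omits the color congruent to $j$ modulo $c$.
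For the core vertices of a layer, join two of them if they are at distance at most $t_s$ and have equal or adjacent images.
By induction, this auxiliary graph has a coloring whose monochromatic components have diameter at most $D_s'$.
In both cases $D'_s$ depends only on $\cW,b,t$ and $s$.
Put $D_s=D_s'+2D_{s-1}+2t$.

\smallskip
\noindent\textbf{Step 3: The bound.}
We show by induction on $s$ that a connected monochromatic subgraph $M$ with stages at most $s$ has diameter at most $D_s$.
Let $\kappa$ be its color.
On $M$, the function $\eta$ avoids the residues $\kappa$ and $\kappa+c$ modulo $p$.
Hence all vertices of stage $s$ in $M$ have the same value of $\eta$.
Consider a path in $M$ whose ends have stage $s$ and whose interior has smaller stages.
Its ends are at distance at most $t_s$.
By \eqref{eq:absorb}, it suffices to show that they lie in one zone or are joined in one auxiliary graph.

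Suppose that the ends have $\eta=i+j$ with $1\le j\le 2c$.
If $j\le c$, the path has no core vertex.
If $j>c$, it avoids the value $i+\kappa$.
In both cases $\eta>i$ on the path, so it stays in the layers $\ge i$ and its ends lie in one zone.

Suppose that the ends have $\eta=i+p$.
They lie in the same layer $\nu_0$, and $\eta>i+c$ on the path.
Zones of type greater than $c$ have stage greater than $s$.
Thus each interior vertex has $\eta>i+p$, or has $\eta=i+p$ and a smaller stage.
In both cases its layer is greater than $\nu_0$.
By the first fact, the ends have equal or adjacent images.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}
For $u\in V$ and $j,r\ge0$, let $Y(u,j,r)$ consist of $u$ and of all vertices $z$ for which there is a sequence $z=z_0,\dots,z_j$ with
\begin{equation}\label{eq:sequence}
z_i\in I(u,z_{i+1}),\qquad S_u(z_i)\ne S_u(z_{i+1})\quad(0\le i<j),\qquad d(z_0,z_j)\le r.
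\end{equation}
We claim that, for fixed $j\le\Delta$ and $r$, the family of these sets over all $G$ and $u$ has dimension at most $\Delta-j$.
We use downward induction on $j$.
The sets $S_u(z_i)$ increase strictly, so $Y(u,\Delta,r)=\{u\}$.

Let $j<\Delta$ and $t\ge1$.
By compactness, it suffices to color each finite subset $Y$ of $Y(u,j,r)$ with a uniform bound.
Let $H$ be the graph on $Y$ that joins vertices at distance at most $t$.

Fix a linear order on $V$.
For each $z$, follow the geodesic from $u$ to $z$ that steps from a vertex $v$ to the least element of $S_v(z)$.
An initial segment of such a geodesic is again one, so they form a spanning tree rooted at $u$.
Write $z\wedge z'$ for the last common ancestor of $z$ and $z'$, where each vertex is an ancestor of itself.
For $z\in Y$, let $\chi(z)$ be the vertex closest to $u$ among the $z\wedge z'$ with $z'\in Y\cap B(z,t)$.
We verify the hypotheses of Lemma~\ref{lem:gluing}.

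First, $\chi^{-1}(v)$ lies within distance $t$ of $Y(v,j+1,r+t)$.
Indeed, let $v=z\wedge z'$ with $z,z'\in Y$ and $d(z,z')\le t$.
If $v\in\{z,z'\}$, there is nothing to prove.
Otherwise $S_v(z)\ne S_v(z')$, and both $z$ and $z'$ have sequences as in \eqref{eq:sequence}.
By Lemma~\ref{lem:metric}~(i), these sequences still satisfy \eqref{eq:sequence} with $v$ in place of $u$.
By Lemma~\ref{lem:metric}~(iii), some $y\in I(v,z)\cap I(v,z')$ is within $t$ of $z$ and $z'$.
The set $S_v(y)$ differs from $S_v(z)$ or from $S_v(z')$.
Placing $y$ in front of the corresponding sequence shows $y\in Y(v,j+1,r+t)$.

Next, let $\Br(v)$ be the set of proper ancestors of $v$ of the form $v\wedge z'$, where $z'$ is within $t$ of a descendant of $v$.
For such a $z'$, let $a$ be any proper ancestor of $v$ and let $s\in B(a,1)$.
By Lemma~\ref{lem:metric}~(iv), the interval $I(s,z')$ meets $B(v,t+1)$. Thus
\[
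d(s,z')-d(v,z')=\min_{w\in B(v,t+1)}\bigl(d(s,w)+d(w,z')-d(v,z')\bigr).
\]
So the restriction of $d_{z'}-d(v,z')$ to $B(v,t+1)$ determines all the sets $S_a(z')$, and hence determines $v\wedge z'$.
Therefore $|\Br(v)|$ is bounded in terms of $\Delta$ and $t$.

Let $Q$ be the graph on $\chi(Y)$ that joins $a$ and $v$ when $a\in\Br(v)$.
If $a,a'\in\Br(v)$ and $a$ is a proper ancestor of $a'$, then $a\in\Br(a')$.
By considering a vertex farthest from $u$ in a cycle or a clique, we see that $Q$ is chordal and has cliques of bounded size.
If $z,z'$ are adjacent in $H$, then $\chi(z)$ and $\chi(z')$ are ancestors of $z\wedge z'$.
If $\chi(z)=z\wedge z''$ is a proper ancestor of $v=\chi(z')$, then $\chi(z)=v\wedge z''\in\Br(v)$.
Thus Lemma~\ref{lem:gluing} applies with $k=\Delta-j-1$, which proves the claim.

Since $Y(u,0,0)=V$, there is a $(2m,D')$-bounded coloring of $V$ with $n+1$ colors, where $D'$ depends only on $\Delta$.
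Divide each color class into its components for steps of length at most $2m$.
The $m$-neighborhoods of these components form the required cover.\qed

\section{The displacement function}\label{sec:displacement}

\subsection{The main theorem}
Fix a cover as in Proposition~\ref{prop:cover}, and put
\[
C_0=1+m+(n+4)D,\qquad C=C_0+2D.
\]
In this section, $g\colon V\to V$ is nonexpansive.

\begin{thm}\label{thm:displacement}
The set $\Min_{\tau(g)+C}(g)$ is nonempty.
For every $\lambda$, any two vertices of $\Min_\lambda(g)$ are joined by a path in $\Min_{\lambda+C}(g)$.
\end{thm}

We call a potential $f$ \emph{$\lambda$-invariant under $g$} if $f\circ g\le f+\lambda$.
This property is preserved by minima, maxima and the addition of constants.
The potential $d_x$ has it whenever $x\in\Min_\lambda(g)$.

\subsection{A fixed point transfer}
Let $K$ be the nerve of the cover, so that $\dim K\le n$.
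For each simplex $\sigma$ of $K$, choose a vertex $x_\sigma$ of $G$ in the intersection of its members.
If $\sigma$ is a face of $\rho$, then $d(x_\sigma,x_\rho)\le D$.
Let $K[\lambda]$ be the full subcomplex of $K$ on the vertices $U$ with $x_U\in\Min_\lambda(g)$.

For $x\in V$, choose a member $U(x)$ that contains $B(x,m)$.
Then $\pi(x,i)=U(x)$ defines a simplicial map from the subposet $V\times[-m,0]$ of $\cP$ to $K$.
We write $K(\cB)$ for the image of a subposet $\cB$.
If $\sigma\in K(\cB)$, then $d(x_\sigma,x)\le D$ for some $(x,i)\in\cB$.

Let $L$ be a finite regular CW complex of dimension at most $n+1$.
Let $(\cB_\alpha)$ be an increasing family of finite $(m-1)$-acyclic subposets of $V\times[-m,0]$, indexed by the cells of $L$.
We call a pair $(\alpha,\sigma)$ \emph{close} if $\sigma\in K(\cB_\beta)$ for some cell $\beta\ge\alpha$.
A close pair remains close if $\alpha$ or $\sigma$ is replaced by a face.

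\begin{lemma}\label{lem:transfer}
Suppose that there is an increasing family of $(m-1)$-acyclic posets $\cB_{\alpha,\sigma}\subseteq\cB_\alpha$, indexed by the close pairs, with $\cB_{\alpha,\sigma}\subseteq B(gx_\sigma,\mu)\times\Z$.
Then there is a chain map $\theta\colon C_*(L)\to C_*(K[\mu+3D])$ such that each $\theta(\alpha)$ is supported in $K(\cB_\alpha)$.
\end{lemma}

\begin{proof}
Let $K_0=\bigcup_\alpha K(\cB_\alpha)$.
For $\sigma\in K_0$ such that $(\alpha,\sigma)$ is not close, put $\cB_{\alpha,\sigma}=\cB_\alpha$.
We obtain an increasing family indexed by all cells of $L\times K_0$, a complex of dimension at most $m$.
By (H2), there is a chain map $\phi$ with $\phi(\alpha\times\sigma)\in C_*(\cB_{\alpha,\sigma})$.
Define linear endomorphisms of $C_*(K_0)$ by $\psi_\alpha(\sigma)=\pi\phi(\alpha\times\sigma)$, and extend linearly in $\alpha$.
Then $\partial\psi_\alpha+\psi_\alpha\partial=\psi_{\partial\alpha}$.

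Order the vertices of $K_0$, write $\sigma^*$ for the cochain dual to $\sigma$, and put
\[
\theta(\alpha)=\sum_{\sigma\in K_0}\sigma^*\frown\psi_\alpha(\sigma).
\]
Here the cap product $\sigma^*\frown[v_0,\dots,v_j]$ is $[v_i,\dots,v_j]$ if $\sigma=[v_0,\dots,v_i]$, and is zero otherwise.
The boundary formula for the cap product gives
\[
\partial\theta(\alpha)=\sum_\sigma\bigl(\delta\sigma^*\frown\psi_\alpha(\sigma)+\sigma^*\frown\partial\psi_\alpha(\sigma)\bigr)
=\sum_\sigma\sigma^*\frown(\psi_\alpha\partial+\partial\psi_\alpha)(\sigma)=\theta(\partial\alpha).
\]
For a vertex $v$ of $L$, the chain map $\psi_v$ factors through $C_*(\cB_v)$.
By (H3), the augmentation of $\theta(v)$ is $1$.
Thus $\theta$ is a chain map.

Each simplex in $\theta(\alpha)$ is a face of a simplex $\rho$ that occurs in $\psi_\alpha(\sigma)$ for some face $\sigma$ of $\rho$.
Then $\rho\in K(\cB_\alpha)$, so $(\alpha,\sigma)$ is close.
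Each vertex $U$ of $\rho$ equals $U(x)$ for some $(x,i)\in\cB_{\alpha,\sigma}$.
Since $x_\sigma$ and $x_U$ are within $D$ of $x_\rho$, we get
\[
d(x_U,gx_U)\le d(x_U,x)+d(x,gx_\sigma)+d(x_\sigma,x_U)\le\mu+3D.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:family}
Let $L$ be a finite simplicial complex of dimension at most $n$, and let $\lambda\in\Z_{\ge0}$.
Suppose that each vertex $v$ of $L$ carries a potential $f_v$ that is $\lambda$-invariant under $g$, with $|f_v-f_{v'}|\le1$ for adjacent $v,v'$.
Suppose also that $f_\alpha=\min_{v\in\alpha}f_v$ is regular for every simplex $\alpha$.
Then there is a chain map $\theta\colon C_*(L)\to C_*(K[\lambda+C_0])$ such that each $\theta(\alpha)$ is supported in $K(\cB(f_\alpha))$.
\end{prop}

\begin{proof}
Take $\cB_\alpha=\cB(f_\alpha)$.
If $(\alpha,\sigma)$ is close, then $f_\alpha(x_\sigma)\le D+1$.
Hence
\[
q_\sigma=\bigl(gx_\sigma,\ \lambda+1+(1+\dim\sigma)D\bigr)
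\]
belongs to $\cI(f_\alpha)$.
The element $q_\sigma$ increases with $\sigma$.
By Proposition~\ref{prop:band}, we can apply Lemma~\ref{lem:transfer} with $\cB_{\alpha,\sigma}=\cB(f_\alpha,q_\sigma)$ and $\mu=\lambda+1+(n+1)D+m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:displacement}}
Fix $o\in V$, put $\lambda=\lfloor\tau(g)\rfloor+1$, and consider
\[
f=\min_{i\ge0}\,(d_{g^io}+\lambda i)-R.
\]
For large $i$ we have $d(o,g^io)\le\lambda i$, so the $i$-th term is at least $d_o$ and can be omitted.
Thus $f$ is a potential, and it is regular for a large integer $R$.
It is $\lambda$-invariant because $d(g^{i+1}o,gx)\le d(g^io,x)$.
Proposition~\ref{prop:family}, with $L$ a point, shows that $K[\lambda+C_0]$ is nonempty.
This proves the first assertion.

For the second, we may assume that $\lambda$ is an integer.
Let $x,y\in\Min_\lambda(g)$, and put $s=d(x,y)$ and $R=3^ms$.
Concatenate the three sequences of potentials
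\begin{gather*}
d_x-j\quad(j=0,\dots,R),\qquad
\min\{d_x-R,\ d_y-j\}\quad(j=R-s,\dots,R+s),\\
d_y-j\quad(j=R+s,\dots,0).
\end{gather*}
Each sequence ends where the next begins.
All terms are $\lambda$-invariant, and they are regular by Proposition~\ref{prop:band}~(i).
Consecutive terms are comparable and differ by at most $1$.
Hence Proposition~\ref{prop:family} applies, with $L$ a path.

Since $\cB(d_x)=\{(x,0)\}$ and $\cB(d_y)=\{(y,0)\}$, the map $\theta$ sends the ends of $L$ to $U(x)$ and $U(y)$.
These two vertices are therefore joined by an edge path $U_0,\dots,U_k$ in $K[\lambda+C_0]$.
Join consecutive terms of $x,x_{U_0},\dots,x_{U_k},y$ by geodesics, which have length at most $2D$.
Every vertex of the resulting walk is within $D$ of $\Min_{\lambda+C_0}(g)$, and so lies in $\Min_{\lambda+C}(g)$.\qed

\section{Groups acting on weakly modular graphs}\label{sec:groups}

In this section, a group $\Lambda$ acts geometrically on $G$, and $Z(g)$ denotes the centralizer of $g\in\Lambda$.

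\subsection{The conjugacy problem}
We begin with a standard observation.

\begin{lemma}\label{lem:cocompact}
For all $g\in\Lambda$ and $\lambda$, the group $Z(g)$ has finitely many orbits on $\Min_\lambda(g)$.
\end{lemma}

\begin{proof}
Write $x\in\Min_\lambda(g)$ as $cx_0$, where $c\in\Lambda$ and $x_0$ belongs to a finite set of orbit representatives.
The element $c^{-1}gc$ moves $x_0$ by at most $\lambda$, so there are finitely many possible pairs $(x_0,c^{-1}gc)$.
Vertices with the same pair lie in one orbit of $Z(g)$.
\end{proof}

\begin{thm}\label{thm:conjugacy}
The following statements hold.
\begin{enumerate}[(i)]
\item The conjugacy problem in $\Lambda$ is solvable.
\item The centralizer of each element is finitely generated.
\item For every $T$, only finitely many conjugacy classes have translation length at most $T$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $o\in V$, put $\|g\|=d(o,go)$, and choose $r$ such that every vertex is within $r$ of $\Lambda o$.
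The finite set $\Sigma=\{g\mid\|g\|\le2r+1\}$ generates $\Lambda$, and the word length satisfies $|g|\le\|g\|+1$ and $\|g\|\le(2r+1)|g|$.

(i) Let $g'=c^{-1}gc$ and $\lambda=(2r+1)\max\{|g|,|g'|\}$.
Both $o$ and $co$ lie in $\Min_\lambda(g)$, so they are joined by a path in $\Min_{\lambda+C}(g)$.
Approximating its vertices by points of $\Lambda o$, we obtain elements $1=c_0,\dots,c_k=c$ with
\[
c_i^{-1}c_{i+1}\in\Sigma,\qquad |c_i^{-1}gc_i|\le\lambda+C+2r+1.
\]
Thus $g$ and $g'$ are conjugate if and only if they are connected by conjugations by generators within the ball of radius $\lambda+C+2r+1$ in $\Lambda$.
The word problem is solvable, because $G$ satisfies a quadratic isoperimetric inequality \cite[Section~9.1]{CCHO20}.
Hence this condition can be decided by a finite search.

(ii) Choose $\lambda$ with $\Min_\lambda(g)\ne\emptyset$.
This set lies in one component of the subgraph induced on $\Min_{\lambda+C}(g)$.
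The component is invariant under $Z(g)$, which acts geometrically on it by Lemma~\ref{lem:cocompact}.

(iii) By Theorem~\ref{thm:displacement}, each $g$ has a conjugate $g'$ with $\|g'\|\le\tau(g)+C+2r$.
\end{proof}

\subsection{Commuting elements}

\begin{thm}\label{thm:commuting}
For every $g\in\Lambda$ there is a constant $C_g$ with the following property.
For every $h\in Z(g)$, some vertex $x$ satisfies $d(x,gx)\le C_g$ and $d(x,hx)\le\tau(h)+C_g$.
\end{thm}

Fix $g$ and an integer $a$ with $\Min_a(g)\ne\emptyset$.
The notation $K[\lambda]$ always refers to $g$.
We will apply (H3) to a subcomplex of some $K[A]$, using two chain maps.
The first extends a map on vertices, and the second pushes chains into a sublevel set of a potential.
For both, the bound on the displacement of $g$ depends only on $a$ and $\Delta$.

\begin{lemma}\label{lem:extend}
Let $L$ be a finite simplicial complex of dimension at most $n$, and let $s\in\Z_{>0}$.
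Let $\varphi$ map the vertices of $L$ to $\Min_a(g)$, with $\diam\varphi(\sigma)\le s$ for every simplex $\sigma$.
Put $\kappa=(n+1)3^ms$.
Then there is a chain map $\theta_1\colon C_*(L)\to C_*(K[a+C_0])$ such that $d(x_\rho,\varphi(\sigma))\le\kappa+D$ for every face $\rho$ of a simplex in $\theta_1(\sigma)$.
\end{lemma}

\begin{proof}
For a point $t$ of a simplex $\sigma$ with barycentric coordinates $(t_v)$, put
\[
f_t=\min_{v\in\sigma}\bigl(d_{\varphi(v)}-\lceil\kappa t_v\rceil\bigr).
\]
Some coordinate satisfies $\kappa t_v\ge3^ms\ge s$.
Hence $\min f_t\le-3^ms$, and the terms with $t_v=0$ can be omitted.
In particular, $f_t$ does not depend on the choice of $\sigma$ containing $t$.

Subdivide $L$ so that the coordinates vary by at most $1/\kappa$ on each small simplex, and label each new vertex $t$ by $f_t$.
The minimum $f$ of the labels of a small simplex in $\sigma$ has its centers in $\varphi(\sigma)$, so it is regular by Proposition~\ref{prop:band}~(i).
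The set $\{f\le0\}$ lies within $\kappa$ of $\varphi(\sigma)$.
Compose the subdivision map with the chain map of Proposition~\ref{prop:family}.
\end{proof}

\begin{lemma}\label{lem:push}
There is $A\ge a+C_0$, depending only on $a$ and $\Delta$, with the following property.
Let $F$ be a regular potential that is a maximum of finitely many functions $d_y+c$ with $y\in\Min_a(g)$ and $c\in\Z$.
Let $L_1\subseteq K[a+C_0]$ be a nonempty finite subcomplex, and let $R_0\in\Z_{\ge0}$ satisfy $F(x_\rho)\le R_0$ for all $\rho\in L_1$.
Then there is a chain map
\[
\theta_2\colon C_*(L_1)\to C_*\bigl(K(\cB(F))\cap K[A]\bigr)
\]
that factors through a contractible complex, such that $d(x_\sigma,x_\rho)\le R_0+C_0$ for every simplex $\sigma$ in $\theta_2(\rho)$.
\end{lemma}

\begin{proof}
For $\rho\in L_1$ and an integer $R\ge R_0$, put $q(\rho,R)=(x_\rho,R+D\dim\rho)\in\cI(F)$.
Choose $R_1>R_0$ such that every $q(\rho,R_1)$ is an upper bound of $\cB(F)$, and let $q_\infty$ be an upper bound of all $q(\rho,R_1)$.
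Let $L_2$ be obtained from $L_1\times[R_0,R_1]$, with the interval divided at the integers, by attaching a cone on $L_1\times\{R_1\}$.
It is a contractible regular CW complex of dimension at most $n+1$.
For $\alpha=\rho\times\{R\}$ or $\alpha=\rho\times[R-1,R]$, put $q_\alpha=q(\rho,R)$.
For the other cells, put $q_\alpha=q_\infty$.
We apply Lemma~\ref{lem:transfer} to the increasing family $\cB_\alpha=\cB(F,q_\alpha)$.

We construct elements $p_{\alpha,\sigma}\in\cI(F)$, increasing with the close pair $(\alpha,\sigma)$, such that
\begin{equation}\label{eq:carrier}
p_{\alpha,\sigma}\le q_\alpha,\qquad p_{\alpha,\sigma}\in B(gx_\sigma,s')\times[0,s'],
\end{equation}
where $s'$ depends only on $a$ and $\Delta$.

First let $(v,U)$ be a close pair of vertices, and put $y=gx_U$ and $e=a+2C_0$.
Since $F$ is $a$-invariant under $g$, we have $F(y)\le D+a\le e$.
Suppose that $v$ lies in the cone, so that $\cB_v=\cB(F)$.
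By regularity, each element of $\cI(F)$ of positive height covers an element of $\cI(F)$.
We descend in this way from $(y,e)$ to an element $p_{v,U}$ of height $0$.

Otherwise $v=(U',R)$ with $R<R_1$.
Since $(v,U)$ is close,
\[
d(x_U,x_{U'})\le D+(R+1+nD+m)+D\le R+C_0.
\]
As $x_{U'}\in\Min_{a+C_0}(g)$, it follows that $d(y,x_{U'})\le R+e$.
Thus $z=(y,-e)$ satisfies $z\le q_v$ and $z+2e\in\cI(F)$.
The up-set $\cI(F)$ is an intersection of principal up-sets.
Lemma~\ref{lem:error} gives $z'\in\cI(F)$ with $z\le z'\le q_v$ and $\hgt(z')\le\hgt(z)+2C_1e$.
If $z'$ has negative height, replace it by an element of height $0$ between $z'$ and $q_v$.
The result is $p_{v,U}$.

For any other close pair $(\alpha,\sigma)$, the elements chosen for the proper faces of $\alpha\times\sigma$ lie below $q_\alpha$, and their number is bounded in terms of $n$.
If they satisfy \eqref{eq:carrier} with a constant $s'$, then they lie in $B(gx_\sigma,s'+D)\times[0,s']$.
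Let $p_{\alpha,\sigma}\le q_\alpha$ be an upper bound given by Lemma~\ref{lem:join}.
The constant is enlarged once for each dimension, so at most $m$ times.
This proves \eqref{eq:carrier}.

Lemma~\ref{lem:transfer} now applies with $\cB_{\alpha,\sigma}=\cB(F,p_{\alpha,\sigma})$ and $\mu=2s'+m$.
Put $A=\max\{\mu+3D,\ a+C_0\}$ and $\theta_2(\rho)=\theta(\rho\times\{R_0\})$.
A simplex $\sigma$ of $K(\cB(F,q(\rho,R_0)))$ satisfies $d(x_\sigma,x_\rho)\le D+R_0+nD+m\le R_0+C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:commuting}]
Let $A$ be as in Lemma~\ref{lem:push}.
By Lemma~\ref{lem:cocompact}, the set $\Min_A(g)$ lies within some integer distance $r$ of $\Min_a(g)$.
Put $s=2r+2D$, let $\kappa$ be as in Lemma~\ref{lem:extend}, and put $r'=\kappa+r+2D$.
These constants do not depend on $h$.

Let $h\in Z(g)$, $\lambda=\lfloor\tau(h)\rfloor+1$ and $o\in\Min_a(g)$, and consider
\[
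F=\max_{i\ge0}\,(d_{h^{-i}o}-\lambda i)-R.
\]
All but finitely many terms are at most $d_o$.
Hence $F$ is a potential, and it is regular for a large integer $R$.
It is $\lambda$-invariant under $h$.
The vertices $h^{-i}o$ lie in $\Min_a(g)$, so $F$ is also $a$-invariant under $g$.
By Proposition~\ref{prop:family} applied to a point, the finite complex $L=K(\cB(F))\cap K[A]$ is nonempty.

For a vertex $U$ of $L$, we have $hx_U\in\Min_A(g)$.
Choose $\varphi(U)\in\Min_a(g)$ within $r$ of $hx_U$, and let $\theta_1$ be given by Lemma~\ref{lem:extend}.
Let $L_1$ consist of the faces of the simplices that occur in its image.
If $\rho$ is a face of a simplex in $\theta_1(\sigma)$, then
\[
d(x_\rho,hx_\sigma)\le r',\qquad F(x_\rho)\le F(x_\sigma)+\lambda+r'\le D+\lambda+r'.
\]
Let $\theta_2$ be given by Lemma~\ref{lem:push} with $R_0=D+\lambda+r'$.

The chain map $\theta_2\theta_1\colon C_*(L)\to C_*(L)$ factors through a contractible complex.
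By (H3), some simplex $\sigma$ occurs in $\theta_2(\rho)$ for a simplex $\rho$ in $\theta_1(\sigma)$.
Then
\[
d(x_\sigma,hx_\sigma)\le R_0+C_0+r'\le\tau(h)+1+D+2r'+C_0.
\]
Finally, $d(x_\sigma,gx_\sigma)\le A+2D$ because $\sigma\in K[A]$.
\end{proof}

\subsection{Axes}

\begin{thm}\label{thm:axis}
For every $g\in\Lambda$, there are $p\ge1$ and $x\in V$ such that $d(x,g^px)=p\,\tau(g)$.
If $g$ has infinite order, then $\tau(g)$ is a positive rational number and $g^p$ translates a bi-infinite geodesic through $x$.
\end{thm}

\begin{proof}
Put $\tau=\tau(g)$ and fix $o\in V$.
Apply Theorem~\ref{thm:commuting} to $h=g^k$.
The displacement function of $g^k$ is invariant under $Z(g)$, so by Lemma~\ref{lem:cocompact} we can take the resulting vertex in a finite set independent of $k$.
Hence there is an integer $e$ with
\begin{equation}\label{eq:rough}
d(o,g^ko)\le k\tau+e-1\qquad(k\ge0).
\end{equation}

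Put $z_i=(g^io,\lfloor i\tau\rfloor)$ and $\cI_j=\bigcap_{i=0}^j\up z_i$.
By \eqref{eq:rough}, we have $z_j+e\in\cI_j$.
Fix a large $N$ and put $w_N=z_N+e$.
Given $w_{j+1}\in\cI_{j+1}\subseteq\cI_j$, Lemma~\ref{lem:error} gives $w_j\in\cI_j$ with $z_j\le w_j\le w_{j+1}$ and $\hgt(w_j)\le\hgt(z_j)+C_1e$.
We obtain a chain $w_0\le\dots\le w_N$ of the form
\[
w_j=(g^jx_j,\ j\tau+\varepsilon_j),\qquad x_j\in B(o,C_1e),\qquad -1\le\varepsilon_j\le C_1e.
\]
If $i<j$ and $x_i=x_j=x$, then $w_i\le w_j$ gives
\begin{equation}\label{eq:return}
\varepsilon_j-\varepsilon_i\ge d(x,g^{j-i}x)-(j-i)\tau\ge0.
\end{equation}

Let $b=|B(o,C_1e)|$, and let $\delta$ be the minimum of $d(x,g^px)-p\tau$ over $x\in B(o,C_1e)$ and $1\le p\le b$.
Any $b+1$ consecutive indices include two with the same $x_j$.
So some $x$ is repeated in at least $\lfloor N/(b+1)\rfloor/b$ disjoint blocks of $b+1$ consecutive indices.
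By \eqref{eq:return}, the numbers $\varepsilon_j$ with $x_j=x$ are nondecreasing, and they increase by at least $\delta$ in each of these blocks.
They are bounded independently of $N$, so $\delta=0$.
This proves the first assertion.

If $g$ has infinite order, then $g^px\ne x$, so $p\tau$ is a positive integer.
For $k\ge1$ we have $kp\tau\le d(x,g^{kp}x)\le k\,d(x,g^px)=kp\tau$.
Thus the translates of a geodesic from $x$ to $g^px$ under the powers of $g^p$ form a bi-infinite geodesic.
\end{proof}

The consequences for subgroups follow by the usual arguments with translation lengths (compare \cite{GS91}).

\begin{coro}\label{cor:subgroups}
The following statements hold.
\begin{enumerate}[(i)]
\item If $g\in\Lambda$ has infinite order and $g^k$ is conjugate to $g^l$, then $|k|=|l|$.
\item Finitely generated abelian subgroups of $\Lambda$ are undistorted.
\item Polycyclic subgroups of $\Lambda$ are virtually abelian.
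\end{enumerate}
\end{coro}

\begin{proof}
(i) We have $|k|\tau(g)=|l|\tau(g)$ and $\tau(g)>0$.

(ii) It suffices to consider a subgroup $\Z^k$.
On this subgroup $\tau$ is homogeneous and subadditive, so it extends to a seminorm on $\mathbb R^k$.
By Theorems~\ref{thm:conjugacy}~(iii) and~\ref{thm:axis}, it is bounded away from zero on $\Z^k\setminus\{0\}$.
Every line through the origin passes arbitrarily close to nonzero lattice points, so the seminorm is a norm.
The claim follows from $d(o,ho)\ge\tau(h)$.

(iii) We use induction on the Hirsch length.
After passing to a subgroup of finite index, an infinite polycyclic subgroup has the form $\Lambda_0\rtimes\langle t\rangle$, where $\Lambda_0$ is virtually abelian by induction.
Let $\Z^k$ be a characteristic subgroup of finite index in $\Lambda_0$.
Conjugation by $t$ preserves the norm $\tau$ on $\Z^k$, so a positive power of $t$ centralizes $\Z^k$.
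Together with $\Z^k$, this power generates an abelian subgroup of finite index.
\end{proof}

\end{document}
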